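# Global capillary water waves in three dimensions under logarithmic decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider three-dimensional capillary water waves of infinite depth. Data of size $\varepsilon$ in an unweighted Sobolev space give solutions for times $\exp(\varepsilon^{-c})$. Under an additional logarithmic, translation-invariant decay condition, the solution is global, stays bounded in the top Sobolev norm, and scatters. Smallness in any one $L^p$ with $1\le p<2$ implies this condition.

## 1. Introduction

The capillary water wave system on $\mathbb R^2$ is
$$
h_t=G(h)\psi,\qquad 
\psi_t=\operatorname{div}\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\frac{|\nabla\psi|^2}{2}+\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)},\tag{1.1}
$$
where $G(h)$ is the Dirichlet–Neumann operator. Let $\Lambda=|D|$, and let $\omega$ denote both $|\xi|^{3/2}$ and the operator $\Lambda^{3/2}$. We take $h,\psi$ modulo constants and set
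$$U=\Lambda h+i\Lambda^{1/2}\psi,\qquad \mathcal D=\partial_t+i\omega .$$
Then (1.1) reads $\mathcal DU=\mathcal N(U)$, with $\mathcal N$ at least quadratic. The physical energy is comparable to $\|U\|_2^2$.

### Previous results

Germain, Masmoudi and Shatah [GMS] proved global existence and scattering in $L^2$ under the hypothesis
$$
\sum_{|\gamma|\le 2K}\|\Gamma^\gamma U_0\|_{H^{9/2}}+\|\Gamma^\gamma\Lambda^{\alpha-1/2}U_0\|_{2}\le\varepsilon .\tag{1.2}
$$
Here $K\ge10$, $\alpha>0$ is small, and $\Gamma$ ranges over scaling, rotation and $\partial^3$. This requires twenty weighted vector fields and $U_0\in H^{64.5}$. Their top Sobolev norm may grow like a small power of $t$. To my knowledge this is still the best global result for (1.1). The global results for gravity–capillary waves [DIPP] and for capillary waves of finite depth [W] also require localized data.

For pure *gravity* waves, Zheng [Z] proved almost global existence without weights, and global existence with a weight $|x|^a$, $a>0$. Ifrim, Pineau and Tataru [IPT] recently removed the weight. Both works use the absence of three-wave resonances, which makes the gravity problem effectively cubic. Capillary waves have a hypersurface of three-wave resonances, so their quadratic terms cannot be removed in this way.

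### The new result

Given $A>0$, define
$$\|U_0\|_*=\sup_{R\ge2}\,(\log R)^A\inf_{g}\big(\|U_0-g\|_{2}+R^{-1}\|g\|_{1}\big).$$

**Theorem 1.** There is an absolute constant $A$ with the following property. For every real $N\ge30$ there is $\varepsilon_0>0$ such that the following hold whenever $\|U_0\|_{H^N}\le\varepsilon\le\varepsilon_0$.

**(a)** System (1.1) has a unique solution $U\in C([-T_\varepsilon,T_\varepsilon];H^N)$, where $T_\varepsilon=\exp(\varepsilon^{-1/A})$. It satisfies $\|U(t)\|_{H^N}\lesssim\varepsilon$.

**(b)** If also $\|U_0\|_*\le\varepsilon$, then the solution is global and $\sup_t\|U(t)\|_{H^N}\lesssim\varepsilon$. Moreover there are $U_{\pm\infty}\in H^N$ such that
$$\|U(t)-e^{-it\omega}U_{\pm\infty}\|_2\lesssim\varepsilon(\log|t|)^{-A}\qquad(\pm t\ge2).$$
In particular, $U$ scatters in $H^n$ for every $n<N$.

The hypothesis in (b) is very weak:
$$\|U_0\|_*\lesssim\|\log^A(2+|x|)\,U_0\|_2,\qquad \|U_0\|_*\lesssim_p\|U_0\|_p\quad(1\le p<2).$$
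To see this, take $g=U_01_{|x|\le\sqrt R}$ in the first case. In the second, take $g=U_01_{|U_0|>R^{-2/p}\|U_0\|_p}$.

Theorem 1 covers all the data of [GMS]. Indeed, (1.2) gives, for dyadic $\mu$,
$$\|P_\mu U_0\|_2+\mu\|xP_\mu U_0\|_2\lesssim\varepsilon\min(1,\mu^{1/2-\alpha}).$$
Hence $\|\langle x\rangle^{1/4}U_0\|_2\lesssim\varepsilon$ when $\alpha<1/4$. For those data, the theorem also removes the growth of the top unweighted Sobolev norm.

I do not prove global existence under the hypothesis of (a) alone. The constants $30$ and $A$ are not optimized.

### Method and credit

The three group velocities of a resonant triad are never collinear. The nonlinear Loomis–Whitney inequality [BCW, BHT] therefore controls the quadratic terms with only a logarithmic loss in time. We use the Cauchy–Schwarz proof of that inequality from [KS]. Its use in quasilinear energy estimates goes back to [IKT].

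The cubic terms in the energy identity gain one derivative, as found in [DIPP] for gravity–capillary waves. The main new step is a trilinear estimate that loses exactly one derivative along the quasilinear flow. Three quarters of this loss come from a modulation norm, and one quarter from local smoothing along Lipschitz curves. The latter is in the spirit of interaction Morawetz estimates [PV, IPT].

No weight is propagated. Instead we use that the frequency-localized nonlinearity lies in $L^1$.

The paralinearization follows [AM, ABZ], in the Weyl form of [DIPP]. The $TT^*$ argument of Lemma 10 is inspired by [DIPP]. The use of the logarithmic endpoint Strichartz estimate follows [Z].

**Notation.** The letters $\lambda,\mu,\nu$ denote dyadic numbers, and $P_\lambda$ are homogeneous Littlewood–Paley projections. We write $u^+=u$ and $u^-=\bar u$, and fix $\lambda_0=2^{10}$. Implicit constants may depend on $N$. Exponents called $C$ or $c$ are absolute.

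## 2. Structure of the equations

In this section $N\ge20$ and $N'=N+3/4$. Time derivatives are expressed as functions of $U$ through (1.1).

### 2.1. Conventions

**Tame maps.** Put
$$\|U\|_{Z_p}=\sum_\mu\langle\mu\rangle^{10}\|P_\mu U\|_p,\qquad b=b(U)=\inf_{4\le p<\infty}p\|U\|_{Z_p}.$$
By Bernstein's inequality, $\sum_\mu\langle\mu\rangle^9\|P_\mu U\|_\infty\lesssim b\lesssim\|U\|_{H^{12}}$.

We allow complex $(h,\psi)$. In that case $U$ means the pair $\Lambda h\pm i\Lambda^{1/2}\psi$, and $|\nabla h|^2$ means $\nabla h\cdot\nabla h$, and likewise for $\psi$.

A Banach-valued map $F$ is *tame* if it is holomorphic on $\{U\in H^N:b<c\}$ and satisfies $\|F(U)\|\lesssim\|U\|_{H^N}$ there. Write $F_1,F_2$ for its linear and quadratic parts. Cauchy's estimates for $\zeta\mapsto F(\zeta U)$ on $|\zeta|<c/b$ give, for $b<c/2$,
$$\|F-F_1\|\lesssim b\|U\|_{H^N},\qquad\|F-F_1-F_2\|\lesssim b^2\|U\|_{H^N}.\tag{2.1}$$

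**Bilinear symbols.** Let $\xi_3=\xi_1+\xi_2$. A symbol $\mathfrak m(\xi_1,\xi_2)$ has *size* $S$ if, on each region $|\xi_j|\sim\lambda_j$, it agrees with the Fourier transform of a measure of mass $\lesssim S$. On that region, the operator $\mathfrak m(u,w)$ is a superposition of products of translates of $u$ and $w$. Sizes multiply, and they follow from the usual bounds on derivatives of $\mathfrak m$.

A *quadratic term of order $j$* is a finite sum of terms $\mathfrak m(U^\pm,U^\pm)$, where $\mathfrak m$ is supported in $|\xi_1|\le2|\xi_2|$ and has size $\lambda_1^{1/2}\langle\lambda_1\rangle^3\lambda_2^j$ for $\lambda_3\ge8$. For *effective order $j$* we also allow the terms
$$\Big(\frac{\omega(\xi_3)-\omega(\xi_2)}{|\xi_1|}\,\mathfrak m\Big)(U^\pm,U),\qquad \mathfrak m\text{ of order }j.\tag{2.2}$$

**Paraproducts.** With $\eta=\zeta-\xi$ and $\theta=(\zeta+\xi)/2$, define
$$\widehat{T_af}(\zeta)=(2\pi)^{-2}\int\chi(|\eta|/|\theta|)\,\chi_0(\theta)\,\hat a(\eta,\theta)\hat f(\xi)\,d\xi .$$
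Here $\chi=1$ near $0$ and vanishes beyond $1/100$. The radial cutoff $\chi_0$ vanishes for $|\theta|\le1$ and equals $1$ for $|\theta|\ge2$.

A symbol has order $m$ if $\|\partial_\xi^\alpha a(\cdot,\xi)\|_{W^{3,\infty}}\lesssim|\xi|^{m-|\alpha|}$ for $|\xi|\ge1/2$. Let $\{a,a'\}=\partial_\xi a\cdot\partial_xa'-\partial_xa\cdot\partial_\xi a'$. We use these standard facts ([M], [ABZ, §3.1], and [DIPP] for the Weyl form):

- $T_a$ maps $H^s$ to $H^{s-m}$, and $T_a^*=T_{\bar a}$.
- $T_aT_{a'}-T_{aa'+\{a,a'\}/(2i)}$ has order $m+m'-2$.
- If $\mathcal F$ is analytic with $\mathcal F(0)=0$, and $f$ is small in $W^{3,\infty}$, then $\|\mathcal F(f)-T_{\mathcal F'(f)}f\|_{H^{s+2}}\lesssim\|f\|_{H^s}$ for $s>0$.

Composing $T_a$ with a multiplier $a_0(D)$ multiplies its bilinear symbol by $a_0(\theta\pm\eta/2)$. So the part of a composition remainder that is linear in $U$ is a Taylor remainder, and each order gained is a factor $\lambda_1/\lambda_2$ in size.

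### 2.2. The Dirichlet–Neumann operator

Let $a=\nabla h$, and let $\Phi(x,y)$, $y<0$, be the velocity potential at height $y+h(x)$. Put
$$\mathbf B=\partial_y\Phi,\qquad\mathbf V=\nabla\Phi-a\mathbf B,\qquad\mathbf G=\mathbf B-a\cdot\mathbf V.$$
Their traces at $y=0$ are $B$, $V$ and $G(h)\psi$. Laplace's equation is $\partial_y\mathbf G+\operatorname{div}\mathbf V=0$.

**Lemma 2.** Suppose $p\|U\|_{Z_p}$ is small. Then $a,B,V,h_t,\psi_t$ are $O(\|U\|_{Z_p})$ in $W^{9,p}$, and $B_t,V_t$ are $O(\|U\|_{Z_p})$ in $W^{7,p}$, uniformly in $p\ge4$.

The map $\mathcal N$ is tame into $H^{N-3/2}$, and the symbols of $\mathcal N_2$ have size $(\min_j\lambda_j)^{1/2}\max_j\lambda_j$. For $U$ small in $H^N$,
$$\|P_\mu\mathcal N\|_\infty\lesssim\mu\langle\mu\rangle^{-8}b^2,\qquad\|P_\mu\mathcal N\|_1\lesssim\mu^{1/2}\langle\mu\rangle\|U\|_{H^N}^2.\tag{2.3}$$

*Proof.* Let $\mathbf F=\nabla_{x,y}\Phi$. Write $(\mathbf V,\mathbf G)=(1-\mathbf A)\mathbf F$, where the matrix $\mathbf A$ has entries $0$, $a_j$ and $-|a|^2$. Then
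$$\mathbf F=\nabla_{x,y}e^{y\Lambda}\psi+\mathcal K(\mathbf A\mathbf F),\qquad\mathcal K=\nabla_{x,y}\Delta_{\rm Dir}^{-1}\operatorname{div}_{x,y}.\tag{2.4}$$

By reflection, $\mathcal K$ is a matrix of double Riesz transforms on $\mathbb R^3$, so its norm on $L^p$ is $O(p)$. The $y$-derivative of its kernel has $L^1_x$ norm $O(y^{-2})$. The vector-valued Calderón–Zygmund theorem in $y$ [BCP] then gives the norm $O(p)$ on $L^2_yL^p_x$. Also, $\mathcal K$ commutes with $\partial_x$.

The first term of (2.4) is $O(\|U\|_{Z_p})$ in $L^2_yW^{10,p}$ and $O(\|U\|_{H^N})$ in $L^2_yH^N$. Moreover
$$\|\mathbf A\mathbf F\|_{L^2H^N}\lesssim\|a\|_\infty\|\mathbf F\|_{L^2H^N}+\|a\|_{H^N}\|\mathbf F\|_{L^2L^\infty}.$$
So the Neumann series for (2.4) converges in both spaces, is holomorphic, and obeys the same two bounds.

Laplace's equation bounds each $y$-derivative at the cost of one $x$-derivative. Hence $\mathbf F\in L^\infty_y(W^{9,p}\cap H^{N-1/2})$ and $\partial_y\mathbf F\in L_y^\infty W^{8,p}$. Differentiating (2.4) in $t$ and solving in $L^2_yW^{8,p}$ bounds $B_t$ and $V_t$. This proves the first assertions and tameness.

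The quadratic terms in (1.1) are $-\operatorname{div}(h\nabla\psi)-\Lambda(h\Lambda\psi)$ and $\frac12((\Lambda\psi)^2-|\nabla\psi|^2)$. With $h$ at frequency $\xi_1$, their symbols are
$$\xi_2\cdot\xi_3-|\xi_2||\xi_3|=-\tfrac12\big(|\xi_1|^2-(|\xi_3|-|\xi_2|)^2\big),\qquad\tfrac12\big(\xi_1\cdot\xi_2+|\xi_1||\xi_2|\big).\tag{2.5}$$
These have sizes $\min(\lambda_1^2,\lambda_2\lambda_3)$ and $\min(\lambda_3^2,\lambda_1\lambda_2)$. This gives the stated size for $\mathcal N_2$, and also the size $\lambda_3(\max_j\lambda_j)^{1/2}$. The latter, with (2.1) and Bernstein's inequality, gives the first bound in (2.3).

Finally, $\psi_t-\Delta h$ is a sum of products of $L^2$ functions. Testing Laplace's equation gives
$$\int(G(h)\psi-\Lambda\psi)\,P_\mu g\,dx=-\iint\mathbf A\mathbf F\cdot\nabla_{x,y}e^{y\Lambda}P_\mu g\,dx\,dy.$$
The right side is $O(\|a\|_2\|\mathbf F\|_{L^2L^2}\,\mu^{1/2}\|g\|_\infty)$. This gives the $L^1$ bound. ∎

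Put $\alpha=(1+|a|^2)^{-1}$ and $\varphi=\psi-T_Bh$, and define
$$\mathsf g^{(1)}=\sqrt{(1+|a|^2)|\xi|^2-(a\cdot\xi)^2},\qquad
\mathsf g=\mathsf g^{(1)}+\frac{\mathsf g^{(1)}\operatorname{div}(\alpha a)+\{\alpha a\cdot\xi,\mathsf g^{(1)}\}}{2\alpha\,\mathsf g^{(1)}},$$
$$\mathsf l=\alpha^{1/2}\big(|\xi|^2-\alpha(a\cdot\xi)^2\big)+\Lambda\Delta h .$$
For real data these symbols are real and even in $\xi$.

**Lemma 3.** We have
$$(\partial_t+iT_{V\cdot\xi})h=T_{\mathsf g}\varphi-\tfrac12T_{\operatorname{div}V}h+R^h,\qquad
(\partial_t+iT_{V\cdot\xi})\varphi=-T_{\mathsf l}h+\tfrac12T_{\operatorname{div}V}\varphi+R^\varphi.$$
Here $R^h$ is tame into $H^{N+1}$ and $R^\varphi$ is tame into $H^{N+1/2}$. The terms $\Lambda R^h_2$ and $\Lambda^{1/2}R^\varphi_2$ have order $-1$.

*Proof.* **First equation.** On $-1\le y\le0$, set $w=\Phi-T_{\mathbf B}h$ and $g=\mathbf G+\operatorname{div}T_{\mathbf V}h$. Then $\nabla_{x,y}w$ and $g$ are tame into $L^2_yH^N$. Paralinearizing the definitions of $\mathbf V$ and $\mathbf G$ gives, modulo maps tame into $L^2_yH^{N+2}$,
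$$\mathbf V\equiv\nabla w-T_a\partial_yw+T_{\partial_y\mathbf V}h,\qquad g\equiv T_{1+|a|^2}\partial_yw-T_a\cdot\nabla w .$$
Hence $\partial_yw\equiv T_\alpha g+T_{\alpha a}\cdot\nabla w$. By Laplace's equation, $\partial_yg=-\operatorname{div}(\nabla w-T_a\partial_yw)$ modulo $L^2_yH^{N+1}$.

So $r=g-T_{\mathsf g}w$ satisfies, modulo $L^2_yH^{N+1}$,
$$\partial_yr+(T_{\mathsf g}T_\alpha-\operatorname{div}T_{\alpha a})r=\mathcal Rw,$$
$$\mathcal R=-T_{\mathsf g}T_\alpha T_{\mathsf g}+\operatorname{div}T_{\alpha a}T_{\mathsf g}-T_{\mathsf g}T_{\alpha a}\cdot\nabla-\operatorname{div}(1-T_{\alpha a\otimes a})\nabla .$$
Modulo order $0$, the symbol of $\mathcal R$ is
$$-\alpha\mathsf g^2+\{\alpha a\cdot\xi,\mathsf g\}+\mathsf g\operatorname{div}(\alpha a)+|\xi|^2-\alpha(a\cdot\xi)^2 .$$
This has order $0$ by the choice of $\mathsf g$. Thus $\mathcal Rw$ is tame into $L^2_yH^{N+1}$.

Up to a smoothing operator, the operator acting on $r$ is $\partial_y+\Lambda$ plus a first-order operator of norm $O(b)$. Apply maximal regularity for $\partial_y+\Lambda$, first to $(1+y)r$ and then to $(1+y)^2r$. It follows that $R^h=r|_{y=0}$ is tame into $H^{N+3/2}$. The first equation follows, since $\operatorname{div}T_V=iT_{V\cdot\xi}+\frac12T_{\operatorname{div}V}$.

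**Second equation.** Paralinearizing (1.1) gives, modulo maps tame into $H^{N+1}$,
$$\psi_t\equiv-T_{\mathsf l}h-T_V\cdot\nabla\psi+T_Bh_t+T_{BV}\cdot\nabla h .$$
Hence $\varphi_t\equiv-T_{\mathsf l}h-T_V\cdot\nabla\varphi$. Now use $T_V\cdot\nabla=iT_{V\cdot\xi}-\frac12T_{\operatorname{div}V}$.

**Quadratic parts.** Terms with $\lambda_1\sim\lambda_2$ have size $\lambda_2^{3/2}$, so they have order $-1$. There are no other terms in $R^\varphi_2$, because $(B_t)_1=\Lambda\Delta h$ was included in $\mathsf l$. In $R^h_2$, the terms in which $\psi$ has low frequency cancel exactly.

When $h$ has low frequency $\eta$, the first symbol in (2.5) equals
$$-\tfrac12\big(|\eta|^2-(\eta\cdot\theta)^2/|\theta|^2\big)+O(|\eta|^4/|\theta|^2).$$
The main term is the symbol of the linear part of $\mathsf g$. The error contributes size $\lambda_1^3\lambda_2^{-3/2}$ to $\Lambda R^h_2$. ∎

### 2.3. A scalar equation and the energy

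Let $\Sigma=(\mathsf{lg})^{1/2}$ and $H=\Sigma+V\cdot\xi$. Then $H-\omega$ is $O(b)$ as a symbol of order $3/2$. The linear part $\Sigma_1$ has order $1/2$ and size $\lambda_1\lambda_2^{1/2}$.

**Proposition 4.** There are maps $z$ and $F$, tame into $H^{N'}$, such that
$$z_t+iT_Hz=F.\tag{2.6}$$
The linear part of $z$ is $\Lambda^{-3/4}T_1U+(1-T_1)U$. At frequencies $\ge4$, $F_1=0$ and $\Lambda^{3/4}F_2$ has order $-1$.

*Proof.* Call an error *admissible* if it has the properties claimed for $F$. Put
$$\mathsf p=(\mathsf l/\mathsf g)^{1/4},\qquad z^0=T_{\mathsf p}h+iT_{1/\mathsf p}\varphi.$$
We have
$$\mathsf{pg}=\Sigma/\mathsf p,\quad\{\mathsf p,\mathsf g\}=\{\Sigma,1/\mathsf p\},\qquad\mathsf l/\mathsf p=\Sigma\mathsf p,\quad\{1/\mathsf p,\mathsf l\}=\{\Sigma,\mathsf p\}.$$
So $T_{\mathsf p}T_{\mathsf g}\varphi-iT_{1/\mathsf p}T_{\mathsf l}h+iT_\Sigma z^0$ has order $-1/2$ relative to $z^0$. The linear parts of $\mathsf p,\mathsf g,\mathsf l,\Sigma$ are at least one order lower than the symbols themselves. The quadratic part of this error therefore has relative order $-3/2$, and the error is admissible.

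Commuting $\partial_t+iT_{V\cdot\xi}$ with $T_{\mathsf p}$ and $T_{1/\mathsf p}$ leaves remainders of relative order $-1$. By scaling, each quadratic remainder of relative order $j\le-1$ has size $\lambda_1^{3/2-j}\lambda_2^j$, which is admissible. Lemma 3 thus gives, up to admissible errors,
$$(\partial_t+iT_H)z^0=T_{\mathsf c}\overline{z^0},\qquad\mathsf c=\frac{\mathsf p_t+\{V\cdot\xi,\mathsf p\}}{\mathsf p}-\tfrac12\operatorname{div}V.$$
The symbol $\mathsf c$ has order $0$. Set
$$\mathsf n=\frac{i\mathsf c_1}{2\omega},\qquad z=z^0+T_{\mathsf n}\overline{z^0}+(1-T_1)U.$$
Since $\mathsf n$ has order $-3/2$, the term $(\partial_t+iT_H)T_{\mathsf n}\overline{z^0}$ is tame into $H^{N'}$. Up to an admissible error, its quadratic part is that of $2iT_{\mathsf n\omega}\overline{z^0}=-T_{\mathsf c_1}\overline{z^0}$. This cancels the quadratic part of $T_{\mathsf c}\overline{z^0}$. ∎

Let $\chi_1(\xi)\ge0$ vanish for $|\xi|\le4\lambda_0$ and equal $1$ for $|\xi|\ge8\lambda_0$. Define
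$$\tilde H=H-\tfrac23|\xi|^{1/2}\Delta h,\qquad\mathsf e=\chi_1\tilde H^{4N'/3},\qquad E=\langle T_{\mathsf e}z,z\rangle .$$
For small $U$, (2.1) gives $E+\|U\|_2^2\sim\|U\|_{H^N}^2$.

**Proposition 5.** There is a quadratic term $\mathfrak q$ of order $-1$, with spectrum in $|\xi|\ge2\lambda_0$, such that
$$\frac{dE}{dt}=\operatorname{Re}\langle\mathfrak q,\Lambda^{2N}U\rangle+O(b^2\|U\|_{H^N}^2).\tag{2.7}$$

*Proof.* By (2.6),
$$\frac{dE}{dt}=\langle(T_{\mathsf e_t}+i[T_H,T_{\mathsf e}])z,z\rangle+2\operatorname{Re}\langle T_{\mathsf e}z,F\rangle .$$
The symbol
$$\tilde H_t+\{H,\tilde H\}=\Sigma_t+V_t\cdot\xi-\tfrac23|\xi|^{1/2}\Delta h_t-\tfrac23\{H,|\xi|^{1/2}\Delta h\}$$
has order $3/2$. Its linear part has order $1/2$, because
$$(V_t)_1\cdot\xi=\xi\cdot\nabla\Delta h=\tfrac23\{\omega,|\xi|^{1/2}\Delta h\}.$$
So $\mathsf e_t+\{H,\mathsf e\}$ has order $2N'$, and its linear part has order $2N'-1$.

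The remainder $i[T_H,T_{\mathsf e}]-T_{\{H,\mathsf e\}}$ has order $2N'-1/2$. Its linear part has order $2N'-1$, since $H_1$ and $\mathsf e_1$ have orders $1$ and $2N'-1/2$.

All these linear parts involve only $\nabla\psi$, $\nabla^2h$ and higher derivatives. This supplies the factor $\lambda_1^{1/2}$ in their size. Together with Proposition 4, this shows that the cubic part of $dE/dt$ has the stated form.

The whole expression extends holomorphically to $b<c$, is $O(\|U\|_{H^N}^2)$ there, and vanishes to third order at $0$. Cauchy's estimate gives (2.7). ∎

**Proposition 6.** Small data in $H^N$ give a unique solution $U\in C([0,1];H^N)$. It satisfies $\|U(t)\|_{H^N}\lesssim\|U_0\|_{H^N}$ and (2.7).

*Proof.* Near $0$, the map $U\mapsto z$ is an analytic diffeomorphism from $H^n$ to $H^{n+3/4}$, for $n=N$ and $n=N-3$. So (1.1) is equivalent to (2.6), and $F$ and $H$ are Lipschitz functions of $z$ at both levels.

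Replace $H$ by $H_\kappa=H/(1+\kappa H)$. This turns (2.6) into an ODE in $H^{N'}$. Since $\{H_\kappa,H\}=0$, the quantity
$$\|z\|_2^2+\langle T_{\chi_1H^{4N'/3}}z,z\rangle\sim\|z\|_{H^{N'}}^2$$
has time derivative $O(\|z\|^2_{H^{N'}})$, uniformly in $\kappa$.

Apply the same estimate at level $N'-3$ to differences, noting that $H_\kappa-H$ is $O(\kappa)$ in order $3$. This gives convergence as $\kappa\to0$, and uniqueness.

To justify (2.7) for the limit, replace $\mathsf e$ by $\mathsf e(1+\kappa\tilde H)^{-2}$ and let $\kappa\to0$. In particular $E$ is continuous. This upgrades the weak continuity of $z$ in $H^{N'}$ to strong continuity. ∎

## 3. Function spaces

Fix $T\ge4$ and an interval $I$ with $|I|\le T$. Put $L=\log T$. We write $x\lessapprox y$ if $x\lesssim L^Cy$ for an absolute constant $C$. Mixed norms are now taken in $(t,x)$, and functions on $I$ are extended by zero.

### 3.1. The modulation norm

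With $W(t)=e^{it\omega}w(t)$, let
$$\|w\|_X=\|w\|_{L^\infty L^2}+\sup_{s>0}s^{-1/2}\|W(\cdot+s)-W\|_{L^2L^2}.$$
Multiplication by the indicator of a time interval is bounded on $X$. So are the operators
$$w^\tau(t)=e^{i\tau\omega}w(t+\tau),\qquad\mathcal M_sw=\frac1s\int_0^sw^\tau\,d\tau .$$
In $\|W(t+s)-W(t)\|_2^2$, write one factor as $\int_t^{t+s}dW$ and use Fubini's theorem. For $w$ on $I$ with $\mathcal Dw\in L^1(I;L^2)$, this gives
$$\|w\|_X^2\lesssim\|w\|_{L^\infty L^2}^2+\sup_{s\ne0}\Big|\int_I\langle\mathcal Dw,\mathcal M_sw\rangle\,dt\Big|.\tag{3.1}$$

The *modulation* of $w$ is the time frequency of $W$. Let $\Pi_M$ be a smooth cutoff to modulations $|\sigma|\le2M$, equal to $1$ for $|\sigma|\le M$. It is an average of the shifts $w^\tau$, so
$$\|(1-\Pi_M)w\|_{L^2L^2}\lesssim M^{-1/2}\|w\|_X,\qquad\|\mathcal D\Pi_Mw\|_{L^2L^2}\lesssim M^{1/2}\|w\|_X.\tag{3.2}$$

Let $w$ be supported in $I$. Then $\Pi_Mw$ is a sum of $O(\log(2+TM))$ pieces $w_{M'}=(\Pi_{M'}-\Pi_{M'/2})w$, where the last piece is instead $\Pi_{M'}w$ with $M'\le1/T$. Each piece satisfies $\|w_{M'}\|_{L^2L^2}\lesssim M'^{-1/2}\|w\|_X$. By Cauchy–Schwarz and Plancherel,
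$$\Pi_Mw=\int_{|\sigma|\le2M}e^{it\sigma}e^{-it\omega}g_\sigma\,d\sigma,\qquad\int\|g_\sigma\|_2\,d\sigma\lesssim\log(2+TM)\|w\|_X.\tag{3.3}$$
Suppose operators $S(t)$ satisfy $\|S(t)g\|_{L^2_t(I)}\le K\|g\|_2$ and $\|S(t)\|\le K'$. Then (3.2) and (3.3) give
$$\|S(t)W(t)\|_{L^2_t}\lesssim\big(K\log(2+TM)+K'M^{-1/2}\big)\|w\|_X.\tag{3.4}$$

Stationary phase gives $\|e^{-it\omega}P_\lambda\|_{L^1\to L^\infty}\lesssim\lambda^2\langle\lambda^{3/2}t\rangle^{-1}$. By $TT^*$ and Young's inequality,
$$\|e^{-it\omega}P_\lambda g\|^2_{L^2(I;L^p)}\lesssim\|g\|_2^2\int_0^T\big(\lambda^2\langle\lambda^{3/2}t\rangle^{-1}\big)^{1-2/p}dt.$$
Now use (3.4) with $M=\lambda^{3/2}$. For $w$ supported in $I$ and of frequency $\sim\lambda$,
$$\|w\|_{L^2L^\infty}\lesssim\lambda^{1/4}\log^2(T+\lambda)\|w\|_X,\qquad\|w\|_{L^2L^{16L}}\lessapprox(\lambda^{1/8}+\lambda^{1/2})\|w\|_X.\tag{3.5}$$
By averaging, $\Pi_Mw$ obeys the same bounds on the whole time axis.

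### 3.2. Local smoothing along curves

Let $e$ be a unit vector, $r\in\mathbb R$ and $\ell\ge1/\lambda$. Put
$$m=\Big\langle\frac{x\cdot e-r}{\ell}\Big\rangle^{-1},\qquad q=\ell\arctan\frac{x\cdot e-r}{\ell}.$$
Then $\partial_eq=m^2$ and $|q(x)-q(y)|\lesssim|x-y|\langle\lambda(x-y)\rangle^2m(x)m(y)$. If $S$ has kernel $O(K\lambda^2\langle\lambda(x-y)\rangle^{-10})$, Schur's test gives
$$[S,q]=m\,O_{L^2\to L^2}(K/\lambda)\,m.\tag{3.6}$$

For $\lambda\ge1$ and $e\in\{\pm e_1,\pm e_2\}$, define the sector
$$S_{\lambda,e}=\{\lambda/8\le|\xi|\le8\lambda,\ \xi\cdot e\ge|\xi|/4\}.$$
Split $P_\lambda=\sum_eP_{\lambda,e}$ smoothly, with symbols supported in $\lambda/2\le|\xi|\le2\lambda$ and $\xi\cdot e\ge|\xi|/2$. Let $\tilde P$ be a smooth cutoff equal to $1$ on $S_{\lambda,e}$, on whose support $\partial_e\omega\ge\lambda^{1/2}/10$.

From now on, $m$ and $q$ are taken with $\ell=\ell_0$, a large constant, and $r=\gamma(t)$, where $|\gamma'|\le\lambda^{1/2}/100$. Taylor expansion of the kernels at frequency $\lambda$ gives
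$$i[\omega,q]=m^2\,\partial_e\omega(D)+m\,O(\ell_0^{-1})\,m .$$
Extend $\partial_e\omega$ from the support of $\tilde P$ to a symbol that is $\ge\lambda^{1/2}/20$, smooth at scale $\lambda$, and constant outside $|\xi|\sim\lambda$. Commuting it with $m$ gives another error of the same form. Hence, for $g$ with spectrum in the support of $\tilde P$,
$$\langle(q_t+i[\omega,q])g,g\rangle\ge\tfrac1{50}\lambda^{1/2}\|mg\|_2^2.\tag{3.7}$$

For $w$ with spectrum in $S_{\lambda,e}$, define
$$\|w\|_Y=\sup_\gamma\|mw\|_{L^2L^2},\qquad\|w\|_{\mathcal Y}=\|w\|_{L^\infty L^2}+\lambda^{-3/4}\|w\|_X+\|w\|_Y .$$
All our norms are invariant under spatial translations. Integrating (3.7) along the free flow gives
$$\|m\,e^{-it\omega}\tilde Pg\|_{L^2(\mathbb R;L^2)}\lesssim\lambda^{-1/4}\|g\|_2.\tag{3.8}$$

**Lemma 7.** Let $w$ be supported in $I$, with spectrum in $S_{\lambda,e}$.

(a) $\|w\|_Y\lessapprox\|w\|_X$.

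(b) $\|\mathcal M_sw\|_Y+\|\Pi_Mw\|_Y\lesssim\|w\|_Y$.

(c) $\|P'(qw)\|_{\mathcal Y}\lessapprox\|w\|_{\mathcal Y}$ for any smooth cutoff $P'$ adapted to $S_{\lambda,e}$.

*Proof.* (a) follows from (3.8) and (3.4) with $M=1$.

(b) Fix $t_0$. Put $\ell=1+\lambda^{1/2}|s|$, $\tilde x=x\cdot e-\gamma(t_0)$ and $g=(1+i\tilde x/\ell)^{-1}w(t_0)$. Commute $\tilde x$ with $e^{i\tau\omega}\tilde P$. This gives
$$e^{i\tau\omega}w(t_0)=(1+i\tilde x/\ell)\,e^{i\tau\omega}\tilde Pg+\frac{\tau\lambda^{1/2}}{\ell}e^{i\tau\omega}g_1+\frac1\ell e^{i\tau\omega}g_2 .$$
Here $g_1,g_2$ have spectrum in the support of $\tilde P$ and norm $\lesssim\|g\|_2$.

For $|\tau|\le|s|$ we have $m(t_0-\tau)|\tilde x|/\ell\lesssim m(t_0-\tau)+1/\ell$. So (3.8) and unitarity give
$$\frac1{|s|}\int_{|\tau|\le|s|}\|m(t_0-\tau)e^{i\tau\omega}w(t_0)\|_2^2\,d\tau\lesssim\frac1\ell\int\langle\tilde x/\ell\rangle^{-2}|w(t_0)|^2dx.$$
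The weight on the right is bounded by an average of translates of $m(t_0)^2$. Integrating in $t_0$ proves the bound for $\mathcal M_s$.

If $k$ is the kernel of $\Pi_M$, then $\Pi_Mw=-\int sk'(s)\mathcal M_sw\,ds$. This proves the bound for $\Pi_M$.

(c) Only the $X$ norm needs proof. Let $Q(t)=e^{it\omega}P'q\tilde Pe^{-it\omega}$ and $S(t)=s^{-1/2}(Q(t+s)-Q(t))$. Since $Q$ is bounded, it suffices to estimate $\|SW\|_{L^2L^2}$. By (3.6),
$$Q'(t)=e^{it\omega}P'm\,O(\lambda^{1/2})\,m\tilde Pe^{-it\omega}.$$
The dual of (3.8) then gives
$$\|S(t)g\|_2^2\lesssim\frac{\lambda^{1/2}}s\int_t^{t+s}\|m(r)\,e^{-ir\omega}\tilde Pg\|_2^2\,dr.$$
Thus $\|S(t)\|\lesssim\lambda^{1/4}$, and $\|Sg\|_{L^2L^2}\lesssim\|g\|_2$ by (3.8).

If $\lambda\le T^2$, apply (3.4) with $M=\lambda^{1/2}$. If $\lambda>T^2$, use $\lambda^{1/4}T^{1/2}\le\lambda^{3/4}$. ∎

## 4. Trilinear estimates

For a fixed choice of signs $\iota_j$, write
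$$\mathcal T(u_1,u_2,u_3)=\iint u_1^{\iota_1}u_2^{\iota_2}u_3^{\iota_3}\,dx\,dt.$$
The factors are localized at dyadic frequencies. The smallest is $\sim\mu$ and the other two are $\sim\lambda$. The resonance function is $\Omega=\sum\iota_j\omega(\xi_j)$, on $\sum\xi_j=0$.

**Lemma 8.** Suppose the modulation of $u_j$ lies in an interval of length $M_j$ inside $[-c\mu\lambda^{1/2},c\mu\lambda^{1/2}]$, with $c$ small. Then
$$|\mathcal T(u_1,u_2,u_3)|\lesssim\mu^{-1/2}\prod_jM_j^{1/2}\|u_j\|_{L^2L^2}.$$

*Proof.* Only triads with $|\Omega|\le3c\mu\lambda^{1/2}$ contribute, so the signs are not all equal. After relabelling and conjugating, the vectors $k_j=\iota_j\xi_j$ satisfy
$$k_1+k_2=k_3,\qquad\Omega=\omega(k_1)+\omega(k_2)-\omega(k_3),\qquad|k_1|\sim\mu,\quad|k_2|\sim|k_3|\sim\lambda.$$
If $k_1,k_2$ are parallel or antiparallel, then $|\Omega|\gtrsim\mu\lambda^{1/2}$. Rotating $k_1$ by an angle $\phi$ changes $\Omega$ by $O(\phi\mu\lambda^{1/2})$. Hence $|k_1\wedge k_2|\sim\mu\lambda$.

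Let $v_j=\nabla\omega(k_j)$ and $r_j=|k_j|^{1/2}$. Since $r_3^2\le r_1^2+r_2^2$,
$$|(v_1-v_3)\wedge(v_2-v_3)|=\frac94\,|k_1\wedge k_2|\,\frac{r_1+r_2-r_3}{r_1r_2r_3}\sim\mu.\tag{4.1}$$
Also $|v_1-v_3|\lesssim\lambda^{1/2}$ and $|v_2-v_3|\lesssim\mu\lambda^{-1/2}$. So both vectors have exactly these sizes, and they are uniformly transversal.

By almost orthogonality, we may restrict each $\xi_j$ to a square of side $c'\mu$ near such a triad. When the $k_j$ vary independently in these squares, the two vectors have relative variation $O(c')$.

Let $F_j$ be the modulus of the space-time Fourier transform of the $j$th factor, and let $S_j$ be the slab supporting it. By Cauchy–Schwarz,
$$(F_1*F_2)^2\le(F_1^2*1_{S_2})\,(F_2^2*1_{S_1}).$$
Therefore
$$\|F_1*F_2\|^2_{L^2(-S_3)}\le\|F_1\|_2^2\|F_2\|_2^2\sup_{p,p'}\big|(-S_3)\cap(p+S_2)\cap(p'+S_1)\big|.$$
On this intersection, take the three modulations as coordinates. By the transversality just proved, this change of variables is injective, with Jacobian $\sim\mu$. So the measure is $\lesssim M_1M_2M_3/\mu$. ∎

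Put $d_\mu=\langle1/\mu\rangle^{1/2-1/(4L)}$. Then $\sum_{\mu\le1}\mu^{1/2}d_\mu\lesssim L$.

**Lemma 9.** For functions supported in $I$,
$$|\mathcal T(u_1,u_2,u_3)|\lessapprox d_\mu\langle\lambda\rangle\prod_j\|u_j\|_X.\tag{4.2}$$
Now let $u$ have frequency $\mu\le c_1\lambda$, with $c_1$ small, and let $w,Z$ have spectra in sectors at frequencies $\sim\lambda\ge1$. Then
$$|\mathcal T(u,w,Z)|\lessapprox d_\mu\langle\mu\rangle\,\lambda\,\|u\|_X\|w\|_{\mathcal Y}\|Z\|_{\mathcal Y}.\tag{4.3}$$

*Proof.* Bernstein's inequality bounds $\mathcal T$ by $T\mu$ times the product of the $L^\infty L^2$ norms. So we may assume $\mu\ge1/T$, which gives $\mu^{-1/2}\lesssim d_\mu$. In (4.3) we may also assume $\lambda\le T$. Let $M_0=c_0\mu\lambda^{1/2}$, with $c_0$ small.

**High modulations.** Suppose one factor carries $1-\Pi_{M_0}$. Bound it by (3.2), a second factor in $L^2L^\infty$ by (3.5), and the third in $L^\infty L^2$. Since $M_0^{-1/2}\lambda^{1/4}\sim\mu^{-1/2}$, this is acceptable for (4.2).

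For (4.3), we can always choose the third factor to be $w$ or $Z$. So we lose only one factor $\lambda^{3/4}$.

It remains to treat the term in which all three factors carry $\Pi_{M_0}$. For (4.2), sum Lemma 8 over the dyadic modulation pieces.

**Low modulations in (4.3).** By (3.3), we may replace $\Pi_{M_0}u$ by $u=e^{it\sigma}e^{-it\omega}g$, with $\|g\|_2=1$ and $|\sigma|\le2M_0$. We first claim that, for $\ell\ge1/\mu$,
$$\iiint\Big\langle\frac{(x-y)\cdot e}{\ell}\Big\rangle^{-2}|u(t,y)|^2|w(t,x)|^2\,dy\,dx\,dt\lesssim(1+\ell)\|w\|_Y^2,\tag{4.4}$$
where $e$ is the direction of the sector of $w$. We may assume $\ell\ge1$. Let
$$Q(t,r)=\int\arctan\Big(\frac{r-y\cdot e}\ell\Big)|u(t,y)|^2dy .$$
By (3.6) at frequency $\mu$, we have $|\partial_tQ|\lesssim\mu^{1/2}\partial_rQ$. So the level sets $\{Q=\phi\}$, $|\phi|<\pi/2$, are curves $r=\gamma_\phi(t)$ with $|\gamma_\phi'|\lesssim\mu^{1/2}$. For $c_1$ small, these curves are allowed in the definition of $Y$. Moreover
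$$\partial_rQ(t,r)\lesssim\int\langle r-r'\rangle^{-2}\partial_rQ(t,r')\,dr'=\int\langle r-\gamma_\phi(t)\rangle^{-2}d\phi .$$
This proves (4.4).

Order the modulations of $w$ and $Z$. By symmetry, it suffices to bound $\mathcal T(u,\Pi_Mw,Z_M)$ for $M\le M_0$. The argument is the same with $\Pi_{M/2}$ in place of $\Pi_M$.

Put $\ell=\lambda^{1/2}/M\ge1/\mu$. Choose a real $\vartheta\in\mathcal S(\mathbb R^2)$ with Fourier support in the unit ball and $\int\vartheta^3=1$. For $n\in\mathbb R^2$ set
$$\vartheta_n=\vartheta(Mt-n_1,\ x\cdot e/\ell-n_2).$$
Multiplication by $\vartheta_n$ changes frequencies by at most $c_0\mu$ and modulations by $O(M)$. Insert $1=\int\vartheta_n^3\,dn$, and use Lemma 8 and Cauchy–Schwarz. With norms in $L^2_{t,x}$,
$$|\mathcal T(u,\Pi_Mw,Z_M)|\lesssim\mu^{-1/2}M^{3/2}\|Z_M\|\Big(\int\|\vartheta_nu\|^2\|\vartheta_n\Pi_Mw\|^2dn\Big)^{1/2}.$$
We have
$$\int\vartheta_n(t,x)^2\vartheta_n(t',y)^2\,dn\lesssim\langle M(t-t')\rangle^{-2}\langle(x-y)\cdot e/\ell\rangle^{-2}.$$
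Apply (4.4) to time translates of $u$, and use Lemma 7(b). This gives
$$\int\|\vartheta_nu\|^2\|\vartheta_n\Pi_Mw\|^2dn\lesssim M^{-1}(1+\ell)\|w\|_Y^2.$$
Hence
$$|\mathcal T(u,\Pi_Mw,Z_M)|\lesssim\mu^{-1/2}(M+\lambda^{1/2})^{1/2}\|w\|_Y\|Z\|_X\lesssim\mu^{-1/2}\langle\mu\rangle^{1/2}\lambda\,\|w\|_{\mathcal Y}\|Z\|_{\mathcal Y}.\qquad∎$$

Next we obtain a power gain when one factor comes from $L^1$ data in the distant past. Let $\beta>0$ be a small absolute constant. A *dispersed wave* on $I$ is a superposition
$$U^d(t)=\int e^{-i(t-s)\omega}P_\nu\delta_y\,d\mathfrak n(s,y,\nu),$$
where $\mathfrak n$ is a complex measure of mass at most $\varepsilon T^\beta$. We require that, on its support, $T^{-\beta}\le\nu\le T^\beta$ and $I-s\subset[T/2,2T]$.

**Lemma 10.** If $\beta$ is small enough, then $P_\nu U^d$ satisfies the following bounds, with its $X$ norm replaced by $\varepsilon T^{-2\beta}\langle\nu\rangle^{-12}$:

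- (3.5), and Bernstein's bound $\|\cdot\|_{L^\infty L^\infty}\lesssim\nu\|\cdot\|_X$;
- (4.2), as any one of the three factors;
- (4.3), as the factor $u$.

*Proof.* The dispersive estimate gives $\|P_\nu U^d(t)\|_p\lesssim\varepsilon T^{2\beta-1+2/p}$ on $I$. This proves the first item. It also bounds $\mathcal T$ by $\varepsilon T^{2\beta}$ times the $L^\infty L^2$ norms of the other two factors.

Let $R=\max(2,\lambda,1/\mu)$ and $u=e^{-i(t-s)\omega}P_\nu\delta_y$. We will show that
$$|\mathcal T(u,w,Z)|\lesssim R^CT^{-c}\|w\|_X\|Z\|_X,\tag{4.5}$$
whichever frequency is smallest.

This suffices. After increasing $C$, (4.5) also holds with $\mathcal Y$ norms. Combine it with the trivial bound, using
$$\min(1,R^CT^{-c})\le R^{1/4}T^{-c/(4C)},\qquad R^{1/4}\lesssim d_\mu\langle\lambda\rangle.$$
Then choose $\beta$ small compared with $c/C$. In proving (4.5) we may assume that $R$ is at most a small power of $T$.

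**Reduction to a kernel.** Translate so that $s=0$ and $y=0$. Insert $\chi(t/T)$, where now $\chi\in C_c^\infty(1/4,4)$ equals $1$ on $[1/2,2]$.

Replacing $w,Z$ by $\Pi_Mw,\Pi_MZ$ with $M=T^{-1/2}$ costs $R^CT^{-1/4}$, by (3.2). By (3.3), it then suffices to prove the bound $R^CT^{-c}$ for the $L^2$ operator norm of the kernel
$$K(\xi',\xi)=a(\xi',\xi)\int\chi(t/T)e^{-it(\Omega(\xi',\xi)-\sigma)}dt,\qquad|\sigma|\le4T^{-1/2}.$$
Here $\xi,\xi'$ are the frequencies of the two factors other than $u$, and $a$ is a product of dyadic cutoffs.

We have $|K|\lesssim_nT\langle T(\Omega-\sigma)\rangle^{-n}$ for every $n$. So $K$ is negligible unless $|\Omega|\lesssim T^{-1/2}$.

Label the triad so that $k_1+k_2=k_3$, without ordering $|k_1|$ and $|k_2|$. We may assume that $u$ carries $k_1$ or $k_3$. Let $\xi$ correspond to the other one of these two. Then $\nabla_\xi\Omega=\pm(v_1-v_3)$, which near resonance has size at least $R^{-C}$ by (4.1).

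**A sublevel estimate.** Fix $\xi$, and let $\tau=\omega(k_1)/(\omega(k_1)+\omega(k_2))$. Near resonance the triangle is nondegenerate. So $(\Omega,\tau)$ determine $\xi'$ up to reflection, and $d\xi'\lesssim R^C\,d\Omega\,d\tau$.

The cosine of the angle between $\xi$ and $v_1-v_3$ is $F(\tau)+O(R^C|\Omega|)$. Here $F$ is a fixed real-analytic algebraic function on $(0,1)$. It is not constant:

- If $\xi=\pm k_3$, then $|F(\tau)|\to1$ as $\tau\to0$. But $|F|<1$ on $(0,1)$, since $k_1\wedge k_3\ne0$.
- If $\xi=\pm k_1$, normalize $|k_3|=1$. At resonance,
$$\tfrac23\,k_1\cdot(v_1-v_3)=\tau-\tfrac12\big(1+\tau^{4/3}-(1-\tau)^{4/3}\big).$$
This vanishes at $\tau=1/2$ and equals $\tau/3+o(\tau)$ as $\tau\to0$.

So $F'$ has finitely many zeros, and $|F'|$ is bounded below by a power of the distance to these zeros and to the endpoints. Hence $|\{|F-y|\le r\}|\lesssim r^c$, uniformly in $y$. It follows that, for every $\xi$ and every unit vector $e$,
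$$\int|K(\xi',\xi)|\,1_{\{|e\wedge\nabla_\xi\Omega|\le R^CT^{-1/4}\}}\,d\xi'\lesssim R^{C'}T^{-c}.\tag{4.6}$$
The analogous coordinates with $\xi'$ fixed give $\int|K|\,d\xi\lesssim R^C$.

**The $KK^*$ argument.** The kernel of $KK^*$ is $\int K(\xi',\xi)\overline{K(\xi'',\xi)}\,d\xi$. Let
$$J=\nabla_\xi\Omega(\xi',\xi)\wedge\nabla_\xi\Omega(\xi'',\xi),$$
and split the integral smoothly at $|J|\sim T^{-1/4}$.

Where $|J|\gtrsim T^{-1/4}$, the phase $t\Omega(\xi',\xi)-t'\Omega(\xi'',\xi)$ has $\xi$-gradient at least $R^{-C}T^{3/4}$, because $t\sim T$. Each integration by parts in $\xi$ gains $R^CT^{-1/2}$. So this part is negligible.

Where $|J|\lesssim T^{-1/4}$, integrate first in $\xi''$ using (4.6), and then in $\xi$. Schur's test gives the bound $R^CT^{-c}$. ∎

## 5. Estimates on one time interval

Let $f(t)=e^{it\omega}U(t)$.

**Proposition 11.** There is an absolute constant $C_0$ such that, for $N\ge30$ and some $c_N>0$, the following holds. Let $U\in C(I;H^N)$ be a solution on $I=[t_0,t_1]$, with $|I|\le T$ and $\sup_I\|U\|_{H^N}\le\varepsilon\le c_N$. Let $U^d$ be a dispersed wave, possibly zero. Suppose that
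$$\|U(t_0)-U^d(t_0)\|_{H^{12}}\le\delta,\qquad\varepsilon T^{-\beta}\le\delta\le\varepsilon,\qquad\delta L^{C_0}\le c_N.$$
Then, for $t\in I$,
$$\|f(t)-f(t_0)\|_2\lesssim L^{C_0}\delta^2,\qquad|E(t)-E(t_0)|\lesssim L^{C_0}\delta\varepsilon^2.$$

*Proof.* Put $U^r=U-U^d$ and
$$\rho=\sup_\mu\langle\mu\rangle^{12}\|P_\mu U^r\|_X,\qquad\mathcal A=\varepsilon+\sup_{\lambda\ge1,\,e}\lambda^N\|P_{\lambda,e}U\|_{\mathcal Y}.$$
Both are finite, by (3.1) and Lemma 2. Assume for now that $\rho\le K\delta$, with $K$ a fixed large constant. This assumption is removed in Step 3.

By Lemma 10, in each estimate listed there, we may treat one factor $P_\mu U$ as though its $X$ norm were $\delta\langle\mu\rangle^{-12}$. In particular, taking $p=16L$ in the definition of $b$,
$$\|b\|_{L^2(I)}\lessapprox\delta.\tag{5.1}$$
Since $U^d$ is a free wave, the actual norm satisfies $\|P_\mu U\|_X\lesssim\varepsilon\langle\mu\rangle^{-12}$.

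**Step 1: quadratic terms.** Let $\mathfrak q$ have effective order $j$, with $|j|\le1$. Let $Z$ be supported in $I$, with spectrum in $S_{\lambda,e}$ and $\lambda\ge\lambda_0$. We claim that
$$\Big|\int_I\langle\mathfrak q,Z\rangle\,dt\Big|\lessapprox\delta\,\mathcal A\,\lambda^{j+1-N}\|Z\|_{\mathcal Y}.\tag{5.2}$$
Decompose the two inputs into frequencies $\mu\lesssim\nu$.

*Case $\mu>c_1\lambda$.* Then $\mu\sim\nu\gtrsim\lambda$. By (4.2), the contribution is
$$\lessapprox\nu^{j+4}\cdot\nu\cdot\delta\nu^{-12}\cdot\mathcal A\nu^{3/4-N}\cdot\lambda^{3/4}\|Z\|_{\mathcal Y},$$
and the sum over $\nu$ obeys (5.2).

*Case $\mu\le c_1\lambda$.* Then $\nu\sim\lambda$. For terms of order $j$, (5.2) follows from (4.3), since $\sum_\mu\mu^{1/2}d_\mu\langle\mu\rangle^{-8}\lesssim L$.

For the terms (2.2), the factor $\mathfrak m/|\xi_1|$ has size $\mu^{-1/2}\langle\mu\rangle^3\lambda^j$. So it suffices to prove
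$$\Big|\int_I\langle[\omega,u]w,Z\rangle\,dt\Big|\lessapprox\mu d_\mu\langle\mu\rangle^{-5}\,\delta\lambda\,\|w\|_{\mathcal Y}\|Z\|_{\mathcal Y},\tag{5.3}$$
where $u$ is a translate of $P_\mu U^\pm$ and $w$ has spectrum in a sector at frequency $\sim\lambda$.

Normalize both $\mathcal Y$ norms to $1$, and let $M=\mu\lambda^{1/2}$. At frequency $\lambda$, the operator $[\omega,u]$ has norm $O(M\|u\|_\infty)$. By (3.2), replacing $w,Z$ by $w'=\Pi_Mw$ and $Z'=\Pi_MZ$ costs
$$M^{1/2}\lambda^{3/4}\|u\|_{L^2L^\infty}=\mu^{1/2}\lambda\|u\|_{L^2L^\infty}.$$
This is acceptable by (3.5). Now integrate over $I$ the identity
$$\langle i[\omega,u]w',Z'\rangle=\frac d{dt}\langle uw',Z'\rangle-\langle u\mathcal Dw',Z'\rangle-\langle uw',\mathcal DZ'\rangle-\langle u_tw',Z'\rangle .$$

- The boundary terms are $O(\|u\|_{L^\infty L^\infty})=O(\mu\delta\langle\mu\rangle^{-12})$.
- The next two terms are $O(M^{1/2}\lambda^{3/4}\|u\|_{L^2L^\infty})$, by (3.2).
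- In the last term, $u_t$ equals $\mp i\omega u$ plus a translate of $P_\mu\mathcal N^\pm$. By (4.3) and Lemma 7(b), the first part contributes $\lessapprox\mu^{3/2}d_\mu\langle\mu\rangle^{-11}\delta\lambda$. By (2.3) and (5.1), the second contributes $\lessapprox\mu\langle\mu\rangle^{-8}\delta^2$.

This proves (5.3), and hence (5.2).

**Step 2: $\mathcal A\lessapprox\varepsilon$.** Frequencies $\lambda\le\lambda_0$ are covered by Lemma 7(a). For $\lambda\ge\lambda_0$, put $P=P_{\lambda,e}$ and $w=\lambda^{N'}Pz$.

Let $r=w-\lambda^{N'}\Lambda^{-3/4}PU$. Both $r$ and $\lambda^{-3/2}\mathcal Dr$ are tame into $L^2$, uniformly in $\lambda$, and have no linear part. So both are $O(b\varepsilon)$ in $L^2$. By (3.1) and (5.1), $\|r\|_{\mathcal Y}\lesssim\varepsilon$. Thus
$$\varepsilon+\|w\|_{\mathcal Y}\sim\varepsilon+\lambda^N\|PU\|_{\mathcal Y}.$$

By (2.6),
$$w_t+iT_Hw=\mathcal G,\qquad\mathcal G=\lambda^{N'}\big(PF+i[T_H,P]z\big).$$
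The maps $\lambda^{-1/2}\mathcal G$ and $\lambda^{-3/2}(T_H-\omega)w$ are tame into $L^2$, uniformly in $\lambda$, and have no linear part.

We identify their quadratic parts. Recall that $H_1=\Sigma_1+\nabla\psi\cdot\xi$. The bilinear symbol of the transport term contains the factor $|\xi_1|^{-1/2}\,\eta\cdot\theta$, and
$$\eta\cdot\theta=\big(\omega(\xi_3)-\omega(\xi_2)\big)\,\frac{|\xi_3|^2-|\xi_2|^2}{2(|\xi_3|^{3/2}-|\xi_2|^{3/2})}.$$
The fraction is smooth and has size $\lambda^{1/2}$. So the quadratic part of $\lambda^{-N}(T_H-\omega)w$ has effective order $1/2$.

Commuting with $P$ gains a factor $\lambda_1/\lambda$. Together with Proposition 4, this shows that $\lambda^{-N}\mathcal G_2$ has effective order $-1/2$. Now (5.2), (2.1) and (5.1) give
$$\lambda^{-1/2}\Big|\int_I\langle\mathcal G,Z\rangle dt\Big|+\lambda^{-3/2}\Big|\int_I\langle(T_H-\omega)w,Z\rangle dt\Big|\lessapprox\delta\mathcal A\|Z\|_{\mathcal Y}.\tag{5.4}$$

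Take $Z=1_I\mathcal M_sw$. By (3.1) and Lemma 7(b),
$$\lambda^{-3/2}\|w\|_X^2\lessapprox\varepsilon^2+\delta\mathcal A^2.$$

For the $Y$ norm, use
$$\frac d{dt}\langle qw,w\rangle=\langle(q_t+i[T_H,q])w,w\rangle+2\operatorname{Re}\langle\mathcal G,P'(qw)\rangle,$$
where $P'=1$ on the spectrum of $\mathcal G$.

In the first term, we may cut off $H-\omega$ to $|\xi|\sim\lambda$. Its kernel then satisfies the hypothesis of (3.6) with constant $O(\varepsilon\lambda^{3/2})$. By (3.7), the first term is therefore $\gtrsim\lambda^{1/2}\|mw\|_2^2$. Integrate over $I$, and use (5.4) and Lemma 7(c). This gives
$$\|w\|_Y^2\lessapprox\varepsilon^2+\delta\mathcal A^2.$$

Hence $\mathcal A^2\lessapprox\varepsilon^2+\delta\mathcal A^2$. Since $\delta L^{C_0}$ is small, $\mathcal A\lessapprox\varepsilon$.

**Step 3: the profile.** Let $\mathcal I(t)=U(t)-e^{-i(t-t_0)\omega}U(t_0)$. By Duhamel's formula and (3.1),
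$$\|\mathcal I\|_X\lesssim\sup_{\|Z\|_X\le1}\Big|\int_I\langle\mathcal N,Z\rangle\,dt\Big|.$$
By (2.1) and (5.1), $\|\mathcal N-\mathcal N_2\|_{L^1L^2}\lessapprox\delta^2$. Write
$$\mathcal N_2(U,U)=\mathcal N_2(U^r,U^r)+\mathcal N_2(U^d,U)+\mathcal N_2(U^r,U^d).$$
Apply (4.2), Lemma 10 and the size bound of Lemma 2. The frequency sum is $\sum_{\mu\lesssim\lambda}\mu^{1/2}d_\mu\,\lambda\langle\lambda\rangle^{-11}\lesssim L$. Therefore
$$\|\mathcal I\|_X\lessapprox\delta^2+\varepsilon^2T^{-2\beta}\lesssim\delta^2.\tag{5.5}$$
This is the first conclusion.

For $\lambda\ge1$, Step 2 also gives $\|P_\lambda\mathcal I\|_X\lessapprox\varepsilon\lambda^{3/4-N}\le\lambda^{-29}$. Interpolating with (5.5),
$$\rho\le C\delta+C_KL^C\delta^{34/29}\le2C\delta,$$
where the first constant $C$ does not depend on $K$.

Extending the time interval by a length at most $\delta$ changes $\rho$ to at most $C'(\rho+\delta)$, because $\mathcal N$ is bounded in $H^{12}$. Choose $K>C'(2C+1)$ and advance from $t_0$ in such steps. This shows that $\rho\le K\delta$ holds on all of $I$.

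**Step 4: the energy.** In (2.7), the error integrates to $\lessapprox\delta^2\varepsilon^2$. In the main term, decompose $\Lambda^{2N}U$ with the projections $P_{\lambda,e}$.

There are $O(L)$ frequencies with $\lambda_0\le\lambda\le T^2$. By (5.2) with $j=-1$, each contributes $\lessapprox\delta\mathcal A^2\lessapprox\delta\varepsilon^2$.

Since $\|\mathfrak q\|_{H^{N+1}}\lesssim b\varepsilon$, the frequencies $\lambda>T^2$ together contribute $\lesssim T^{-2}\varepsilon^2\|b\|_{L^1(I)}\lessapprox\delta\varepsilon^2$. ∎

## 6. Proof of Theorem 1

Take $A=5(C_0+1)$. By time reversibility it suffices to consider $t\ge0$. By Proposition 6, a solution continues as long as it is small in $H^N$. Recall that $\|U\|_{H^N}^2\sim E+\|f\|_2^2$.

**(a)** Suppose $\|U\|_{H^N}\le2C_1\varepsilon$ on $[0,t_1]\subset[0,T_\varepsilon]$. Apply Proposition 11 with $T=T_\varepsilon$ and $U^d=0$, and with $2C_1\varepsilon$ in place of both $\varepsilon$ and $\delta$.

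We have $\varepsilon L^{C_0}\le\varepsilon^{4/5}$. So the increments of $f$ and $E$ are $o(\varepsilon)$ and $o(\varepsilon^2)$. For $C_1$ large, this gives $\|U\|_{H^N}\le C_1\varepsilon$. A continuity argument proves (a).

**(b)** We show by induction that, for every dyadic $S\ge4$, the solution exists on $[S,2S]$ and satisfies there
$$\|f(t)-f(S)\|_2\le\varepsilon(\log S)^{-A-1},\qquad|E(t)-E(S)|\le\varepsilon^2(\log S)^{-2}.\tag{6.1}$$
These bounds are summable in $S$. They therefore imply $\|U\|_{H^N}\le C_1\varepsilon$, with $C_1$ fixed.

Let $T_0$ be a large constant depending on $N$. For $S\le T_0$ and $\varepsilon$ small, (6.1) follows as in (a). Now let $T>T_0$ be dyadic, and assume (6.1) for all $S<T$.

Use $\|U_0\|_*\le\varepsilon$ with $R=T^{\beta/2}$. This gives $g$ with
$$\|g\|_1\lesssim\varepsilon T^{\beta/2},\qquad\|U_0-g\|_2\lesssim\varepsilon L^{-A}.$$
Choose a dyadic $S\sim T^{\beta/2}$, and put
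$$g_T=g+\int_0^Se^{is\omega}\mathcal N(s)\,ds .$$
Then $f(T)-g_T=(U_0-g)+(f(T)-f(S))$. Summing (6.1) gives
$$\|f(T)-g_T\|_2\lesssim\varepsilon L^{-A}.$$

Let $K=L^{A/N}$, and define
$$U^d(t)=e^{-it\omega}\sum_{T^{-\beta}\le\nu\le K}P_\nu g_T.$$
By the $L^1$ bound in (2.3), this is a superposition of the required form on $[T,2T]$, with mass $\lesssim\varepsilon T^{\beta/2}LK^{3/2}$. For $T_0$ large, the mass is at most $\varepsilon T^\beta$ and $K\le T^\beta$. So $U^d$ is a dispersed wave.

By (2.3) and Bernstein's inequality, the frequencies of $g_T$ below $T^{-\beta}$ have $L^2$ norm $\lesssim\varepsilon T^{-\beta/2}$. Hence
$$\|U(T)-U^d(T)\|_{H^{12}}\lesssim\varepsilon\big(K^{12}L^{-A}+K^{12-N}+T^{-\beta/2}\big)\lesssim\varepsilon L^{-3A/5},$$
where we used $12/N\le2/5$.

Apply Proposition 11 with $\delta=C\varepsilon L^{-3A/5}$, on any $[T,t_1]\subset[T,2T]$ on which $\|U\|_{H^N}\le2C_1\varepsilon$. Its hypotheses hold for $T_0$ large and $\varepsilon$ small. We obtain
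$$\|f(t)-f(T)\|_2\lesssim\varepsilon^2L^{C_0-6A/5}=\varepsilon^2L^{-A-1},\qquad|E(t)-E(T)|\lesssim\varepsilon^3L^{C_0-3A/5}\le\varepsilon^3L^{-2}.$$
For small $\varepsilon$, this gives (6.1) for $S=T$ on $[T,t_1]$, and so $\|U\|_{H^N}\le C_1\varepsilon$ there. By continuity we may take $t_1=2T$. This closes the induction.

The solution is therefore global and bounded in $H^N$. By (6.1), $f(t)$ converges in $L^2$ to a limit $U_{+\infty}$, at the rate $\varepsilon(\log t)^{-A}$. The uniform bound gives $U_{+\infty}\in H^N$, and interpolation gives convergence in $H^n$ for every $n<N$. ∎

## References

[ABZ] T. Alazard, N. Burq, C. Zuily, *On the water-wave equations with surface tension*, Duke Math. J. 158 (2011).

[AM] T. Alazard, G. Métivier, *Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves*, Comm. Partial Differential Equations 34 (2009).

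[BCP] A. Benedek, A. P. Calderón, R. Panzone, *Convolution operators on Banach space valued functions*, Proc. Nat. Acad. Sci. USA 48 (1962).

[BCW] J. Bennett, A. Carbery, J. Wright, *A non-linear generalisation of the Loomis–Whitney inequality and applications*, Math. Res. Lett. 12 (2005).

[BHT] I. Bejenaru, S. Herr, D. Tataru, *A convolution estimate for two-dimensional hypersurfaces*, Rev. Mat. Iberoam. 26 (2010).

[DIPP] Y. Deng, A. D. Ionescu, B. Pausader, F. Pusateri, *Global solutions of the gravity-capillary water-wave system in three dimensions*, Acta Math. 219 (2017).

[GMS] P. Germain, N. Masmoudi, J. Shatah, *Global existence for capillary water waves*, Comm. Pure Appl. Math. 68 (2015); arXiv:1210.1601.

[IKT] A. D. Ionescu, C. E. Kenig, D. Tataru, *Global well-posedness of the KP-I initial-value problem in the energy space*, Invent. Math. 173 (2008).

[IPT] M. Ifrim, B. Pineau, D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.

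[KS] H. Koch, S. Steinerberger, *Convolution estimates for singular measures and some global nonlinear Brascamp–Lieb inequalities*, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).

[M] G. Métivier, *Para-differential calculus and applications to the Cauchy problem for nonlinear systems*, Edizioni della Normale, 2008.

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[W] X. Wang, *Global regularity for the 3D finite depth capillary water waves*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[Z] F. Zheng, *Long-term regularity of 3D gravity water waves*, Comm. Pure Appl. Math. 75 (2022).
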